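\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\TT}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\bM}{\mathbb M}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\bN}{\mathbf N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fn}{\mathfrak n}
\newcommand{\sG}{\mathsf G}
\newcommand{\sB}{\mathsf B}
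\newcommand{\sT}{\mathsf T}
\newcommand{\sU}{\mathsf U}
\newcommand{\la}{\lambda}
\newcommand{\veps}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ev}{\operatorname{ev}}

\title[From brick manifolds to zastava spaces]{From brick manifolds to zastava spaces via quantum cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the zastava spaces of simply laced type are spectra of equivariant quantum cohomology rings. The variety involved is a Calabi--Yau vector bundle over a smooth quiver Grassmannian which compactifies the representation space of a Dynkin quiver. Its K\"ahler parameters become the moduli of a triple of flags. This explains, by an isomorphism of rings, why Toda eigenfunctions appear in the Betti numbers of brick-type varieties. A doubled construction realizes in the same way all transversal slices to the base point in the affine Grassmannian. In both cases the quantum $D$-module is free of rank one over the quantized Coulomb branch algebra.
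\end{abstract}

\maketitle

\section{Introduction}

Escobar's brick manifolds \cite{E16} are fibers of Bott--Samelson maps; the basic example is the toric variety of Loday's associahedron \cite{DSV19}. Labelle \cite{L25} attached a non-toric version of this example to every dimension vector $\bd$ of type $A$ and related it to the Toda system. Let $J_\bd(t)$ be the Hilbert series of the zastava space $Z^\bd$ of based quasimaps of degree $\bd$ from $\PP^1$ to the flag variety. This series is a specialized coefficient of the $q$-Toda eigenfunction \cite{GL03,BF14}. Put $(t)_\bd=\prod_p\prod_{r=1}^{d_p}(1-t^r)$. Labelle showed that $(t)_\bd^2J_\bd(t)$ is a polynomial, and conjectured that it is the Poincar\'e polynomial of his variety. Feigin and Reineke \cite{FR25} then described these varieties as Grassmannians of bimodules and placed them in a family of smooth equivariant compactifications of quiver representation spaces $R_\bd(Q)$.

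An equality of generating functions does not say why functions on a space of curves in a flag variety should be related to the cohomology of a compactified representation space. Nor does it account for the square in the denominator: the factorization map of $Z^\bd$ produces only one factor $(t)_\bd$. The purpose of this paper is to answer both questions, in all simply laced types, by an isomorphism of rings.

Let $Q$ be a Dynkin quiver with alternating orientation, let $W_p$ be vector spaces of dimensions $d_p$, and let $G_\bd=\prod_pGL_{d_p}$. We consider the subfunctors $U$ of the functor
\[
L\mapsto\bigoplus_{p\in Q_0}L_p\otimes W_p
\]
on representations of $Q$ such that $\dim U(L)=\sum_{i\text{ source}}d_i\dim L_i$. They form a smooth projective quiver Grassmannian. One of its connected components, denoted by $X$, is a $G_\bd$-equivariant compactification of $R_\bd(Q)$. It carries a natural vector bundle of rank $\sum_pd_p^2$ whose total space $Y$ has trivial canonical class and an action of $G_\bd\times G_\bd$. We write $QH$ for small quantum cohomology with coefficients in the Novikov field $\Lambda$.

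Let $\sG\supset\sB=\sT\sU$ be the simply connected group of type $Q$ and a Borel subgroup. A point of $Z^\bd$ meets the Schubert divisors of the opposite flag in the zeros of monic polynomials $A_p(u)$ of degrees $d_p$. Moving this flag by $n^{-1}\in\sU$ gives polynomials $A^n_p(u)$. Let $\sU_\bd$ be the image of $\sU$ in the automorphism group of $Z^\bd$.

\begin{theoremA}\label{thmA}
There is an isomorphism of graded $\Lambda$-algebras
\[
\C[Z^\bd]\otimes\Lambda\ \simeq\ QH^*_{G_\bd\times G_\bd}(Y).
\]
It identifies the Chern polynomials of the first factor $G_\bd$ with the $A_p(u)$, and those of the second factor with the $A^n_p(u)$, for a unique $n\in\sU_\bd(\Lambda)$. The element $n$ is generic up to conjugation by $\sT$.
\end{theoremA}

So the two factors $(t)_\bd$ come from two flags, and the K\"ahler parameters of $Y$ record the position of these flags relative to the base point. The zastava space degenerates flatly to $\operatorname{Spec}H^*_{G_\bd}(X)\times\mathbb A^{|\bd|}$. Its Artinian reduction by two general flags is a deformation of $H^*(X)$ and has the strong Lefschetz property. The Euler characteristic of $X$ counts rational curves in $\sG/\sB$ (Corollary \ref{cor:general}).

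The same mechanism works for the affine Grassmannian of $\sG$. Suppose that the coweight $\sum_pd_p\alpha_p^\vee$ is dominant. Let $\mathcal W^\bd$ be the intersection of its spherical Schubert variety with the open $\sG[u^{-1}]$-orbit of the base point. The nilpotent cone of $\mathfrak{sl}_n$ is an example.

\begin{theoremA}\label{thmB}
For every such $\bd$ there is an explicit smooth $G_\bd\times G_\bd$-variety $Y^\sharp$ with trivial canonical class and an isomorphism of graded $\Lambda$-algebras
\[
\C[\mathcal W^\bd]\otimes\Lambda\ \simeq\ QH^*_{G_\bd\times G_\bd}(Y^\sharp).
\]
\end{theoremA}

Both isomorphisms are classical limits of a statement about modules. That statement holds for a class of varieties which we call Calabi--Yau models (Definition \ref{def:model}). The class contains $Y$, $Y^\sharp$, and a vector bundle over each associahedral brick manifold.

\begin{theoremA}\label{thmC}
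The equivariant quantum $D$-module of a Calabi--Yau model is a free module of rank one, generated by the class $1$, over the quantized zastava algebra or the truncated Yangian, respectively.
\end{theoremA}

The prototype for these results is the Peterson isomorphism \cite{LS10,Ch22}. Following a proposal of Teleman \cite{T21}, actions of Coulomb branch algebras on equivariant quantum cohomology were constructed by Gonz\'alez, Mak and Pomerleano \cite{GMP23} and, in general, by Chan, Chan and Lam \cite{CCL25}. In those works the quantum cohomology gives a Lagrangian subvariety of the Coulomb branch. What is new here is that, after doubling the group, suitable varieties recover the \emph{whole} Coulomb branch. For tori, a close relative of Theorem \ref{thmC} is Iritani's mirror construction for toric manifolds \cite{I17b}. The appearance of cluster relations in quantum cohomology \cite{BPZ15,ZZ25} suggested the form of Theorem \ref{thmA}. Grassmannians of subfunctors were used to desingularize quiver Grassmannians in \cite{CFR13}, and they are closely related to graded quiver varieties \cite{KS16}. We compute Betti numbers by the method of Weil and Batyrev \cite{Ba99}.

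In type $A$ our $X$ is in general not Labelle's variety, and we make no claim about the latter outside the toric case and type $A_2$. We also do not treat slices to points other than the base point, and we do not give a closed formula for $n$.

Section \ref{sec:coulomb} collects the facts on Coulomb branches that we use and defines Calabi--Yau models. The Grassmannians $X$ are introduced in section \ref{sec:grass}, the models $Y$ and $Y^\sharp$ in section \ref{sec:models}, and examples follow in section \ref{sec:examples}. In section \ref{sec:betti} we compute Betti numbers, and in section \ref{sec:shift} we set up the action by shift operators. The isomorphisms are proved in section \ref{sec:iso}. Section \ref{sec:flag} identifies the second flag and completes the proof of Theorem \ref{thmA}.

\section{Quivers and Coulomb branches}\label{sec:coulomb}

We work over $\C$, and give $H^{2k}$ degree $k$. Let $Q$ be a quiver whose connected components are of type $A$, $D$ or $E$, with arrows $a:i\to j$. We write $i\sim j$ for adjacent vertices. After deleting vertices we may assume that all $d_p$ are positive. Let $V=(V_p)_{p\in Q_0}$ be vector spaces of dimensions $d_p$ with chosen bases. Let $G=\prod_pGL(V_p)$, with diagonal torus $T$ and Weyl group $\fS$. The standard characters of $T$ are $w=(w_{p,r})$, and the dual coweights are $\veps_{p,r}$. For a coweight $\la$ put $|\la|_p=\sum_r\la_{p,r}$.

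\subsection{Zastava spaces}
Let $\mathsf V_p$ be the fundamental representations of $\sG$, with highest weight vectors $v_p$ and dual weight covectors $v_p^*$. Let $\mathsf e_p,\mathsf f_p$ be the Chevalley generators. The variety $Z^\bd$ consists of the tuples of polynomials
\[
\sigma_p(u)=u^{d_p}v_p+(\text{lower terms in }u)\in\mathsf V_p[u]
\]
such that $(\sigma_p(u))_p$ lies in the closure of $\sG\cdot(v_p)_p$ for all $u\in\C$. It is irreducible, and loop rotation grades its coordinate ring. We put
\[
A_p(u)=\langle v_p^*,\sigma_p(u)\rangle,\qquad B_p(u)=\langle v_p^*,\mathsf e_p\sigma_p(u)\rangle .
\]
The coefficients of these polynomials generate the function field of $Z^\bd$. The group $\sU$ acts on $Z^\bd$, and we write $F^n(\sigma)=F(n\sigma)$ for a function $F$.

\subsection{Monopole operators}
We treat two cases in parallel. Each specifies integers $m_p$ and a set of \emph{admissible} coweights of $T$.
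\begin{itemize}
\item[(Z)] All $m_p$ are zero, and $\la$ is admissible if all $\la_{p,r}\ge0$.
\item[(S)] The numbers $m_p=2d_p-\sum_{j\sim p}d_j$ are assumed non-negative, and all coweights are admissible.
\end{itemize}
Put
\[
R(V)=\bigoplus_{a:i\to j}\Hom(V_i,V_j),\qquad N=R(V)\oplus\bigoplus_p\Hom(V_p,\C^{m_p}).
\]
Below, $\xi$ runs over the weights of $N$ with multiplicities and $\gamma$ over all roots of $G$. No $\xi$ is zero.

Let $\cD=\bigoplus_\la\C(w,z)D_\la$ be the algebra of difference operators, with $D_\la D_\mu=D_{\la+\mu}$ and $D_\la\psi(w,z)=\psi(w+\la z,z)D_\la$. Put
\[
e_\la=\prod_\xi\prod_{c=1}^{\xi(\la)}(\xi+cz),
\]
where the inner product is $1$ if $\xi(\la)\le0$. Call $\la$ minuscule if $\gamma(\la)\le1$ for all $\gamma$. For such $\la$, and a polynomial $\psi(w)$ invariant under the stabilizer $\fS_\la$, define
\[
\Theta_{\la,\psi}=\sum_{\tau\in\fS/\fS_\la}\tau\left(\frac{\psi\,e_\la}{\prod_{\gamma(\la)=1}\gamma}\right)D_{\tau\la}.
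\]
Let $\cA\subset\cD$ be the subalgebra generated by $z$ and the $\Theta_{\la,\psi}$ with $\la$ admissible, and let $\cR=\cA/z\cA$.

We say that $D_\la$ has \emph{weight} $(|\la|_p)_p$. Any $\fS$-invariant integral linear function $\delta$ defines a second grading, by $\deg w=\deg z=1$ and $\deg D_\la=\delta(\la)$. With $c_+=\max(c,0)$ put
\[
\Delta(\la)=\delta(\la)+\sum_\xi\xi(\la)_+-\sum_\gamma\gamma(\la)_+ .
\]
Let $\Pi_\la(t)$ be the Hilbert series of $\C[w]^{\fS_\la}$.

\begin{thm}[\cite{BFN18,BFN19,W19}]\label{thm:BFN}
\leavevmode
\begin{enumerate}
\item In case {\rm(S)}, $\cA$ is the quantized Coulomb branch algebra of $(G,N^*)$, which is a truncated Yangian. In case {\rm(Z)} it is the positive part of that algebra, the quantized zastava. The ring $\cR$ is commutative.
\item As a bigraded vector space, $\cR$ is a direct sum, over the admissible dominant $\la$, of subspaces of weight $(|\la|_p)_p$ with Hilbert series $t^{\Delta(\la)}\Pi_\la(t)$.
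\item In case {\rm(S)}, $\cR\simeq\C[\mathcal W^\bd]$. In case {\rm(Z)}, $\cR\simeq\C[Z^\bd]$ in such a way that $A_p(u)=\prod_r(u-w_{p,r})$ and $B_p(w_{p,r})=y_{p,r}$, where $y_{p,r}=e_{\veps_{p,r}}D_{\veps_{p,r}}\bmod z$.
\end{enumerate}
\end{thm}

For (1) see \cite[Proposition 6.8]{BFN18}, \cite[Appendices A, B]{BFN19} and \cite{W19}; the case (Z) is also reviewed in \cite{MW26}. Part (2) is the monopole formula \cite[\S2(iii)]{BFN18}, and (3) is \cite[Theorem 3.1, Corollary 3.4, Theorem 3.10]{BFN19}. These papers have $\xi+(c-\frac12)z$ in place of $\xi+cz$. As $Q$ is a forest, the difference is absorbed by shifting the $w_{p,r}$ by multiples of $z$ depending only on $p$, and by specializing the flavor parameters to multiples of $z$. Signs in the $y_{p,r}$ are absorbed by the action of $\sT$.

The loop rotation grading on $\C[\mathcal W^\bd]$ is the one with $\Delta(\la)=\Delta(-\la)$. On $\C[Z^\bd]$ it is given by $\delta(\veps_{p,r})=d_p-\sum_{i\to p}d_i$. In the latter case
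\begin{equation}\label{eq:DeltaZ}
\Delta(\la)=\sum_{k\ge1}\langle\be_k,\be_k\rangle,\qquad \be_k=\bigl(\#\{r:\la_{p,r}\ge k\}\bigr)_p,
\end{equation}
where $\langle\ ,\ \rangle$ is the Euler form of $Q$, and the monopole formula gives $J_\bd(t)$ \cite[Theorem 2.1]{L25}.

\subsection{Calabi--Yau models}
Let $V',G',T',N',w'$ be second copies of the objects above, and put $\GG=G\times G'$ and $\TT=T\times T'$. Consider the $\GG$-variety
\[
Y^\circ=\{(x,x',\phi):x\in N,\ \phi:V\xrightarrow{\sim}V',\ x'=\phi\cdot x\}\simeq G\times N .
\]
It maps to the representation
\[
\bN=\begin{cases}N\oplus N'\oplus\bigoplus_p\Hom(V_p,V'_p)&\text{in case (Z)},\\ N\oplus N'&\text{in case (S)}.\end{cases}
\]

\begin{dfn}\label{def:model}
A \emph{Calabi--Yau model} is a smooth irreducible $\GG$-variety $Y$ with trivial canonical bundle which contains $Y^\circ$ as an invariant open subset, such that $Y^\circ\to\bN$ extends to a projective morphism $\pi:Y\to\bN$.
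\end{dfn}

Since $Q$ is acyclic, some cocharacter of $\TT$ has only positive weights on $\bN$. The domain $\mathcal O(Y)$ is finite over $\C[\bN]$. Hence its $\TT$-weights lie in a strictly convex cone and $\mathcal O(Y)^\TT=\C$. Thus $Y$ is semiprojective in the sense of both \cite{HRV15} and \cite[\S2.1]{I17a}.

Let $\omega$ be a nowhere vanishing top form on $Y$. All units on $G\times N$ are multiples of characters. So, after rescaling,
\begin{equation}\label{eq:omega}
\omega|_{Y^\circ}=\prod_p(\det\phi_p)^{c_p}\,\omega_G\wedge dx
\end{equation}
for some integers $c_p$, where $\omega_G=\prod_p(\det\phi_p)^{-d_p}d\phi$ is the invariant form. Given $Y$, we grade $\cA$ by
\[
\delta(\la)=\sum_pc_p|\la|_p-\sum_\xi\xi(\la).
\]
Then
\begin{equation}\label{eq:Delta}
\Delta(\la)=\sum_pc_p|\la|_p+\sum_\xi(-\xi(\la))_+-\sum_\gamma\gamma(\la)_+ .
\end{equation}
Lemma \ref{lem:grading} will show that this is the loop rotation grading.

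\section{A class of Grassmannians of subfunctors}\label{sec:grass}

In this section and the next, $Q$ has alternating orientation. The letter $i$ denotes a source and $j$ a sink; isolated vertices count as sources. We write $P_p,I_p,S_p$ for the projective, injective and simple representations. Linear covariant functors from representations of $Q$ to vector spaces are the same as modules over the Auslander algebra of $Q$, which has global dimension at most two.

Given spaces $W_p$ of dimensions $d_p$, consider the functor
\[
M(L)=\bigoplus_pL_p\otimes W_p
\]
and the additive functions $\mathbf u(L)=\sum_id_i\dim L_i$ and $\mathbf f(L)=\sum_jd_j\dim L_j$. Let $\Gr_{\mathbf u}(M)$ be the projective scheme of subfunctors $U\subset M$ with $\dim U(L)=\mathbf u(L)$ for all $L$. We write $F=M/U$, and view $U(L)$ and $F(L)$ as vector bundles of ranks $\mathbf u(L)$ and $\mathbf f(L)$.

An element $h\in R(W)$ defines the endomorphism $\tilde h=\sum_aL_a\otimes h_a$ of $M$. Any product of two such endomorphisms is zero. So the additive group $R(W)$ acts on $M$, and on $\Gr_{\mathbf u}(M)$, by $1+\tilde h$. Put $U_0(L)=\bigoplus_iL_i\otimes W_i$ and $U_h=(1+\tilde h)U_0$.

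\begin{prop}\label{prop:smooth}
The scheme $\Gr_{\mathbf u}(M)$ is smooth, and $h\mapsto U_h$ is a $\prod_pGL(W_p)$-equivariant open embedding of $R(W)$.
\end{prop}
\begin{proof}
We have $L_p=\Hom(P_p,L)=\Hom(L,I_p)^*$. Hence $M$ is both projective and injective. A submodule $U$ of the projective module $M$ has projective dimension at most one. Thus $\Ext^2(U,-)=0$, and the exact sequence $\Ext^1(U,M)\to\Ext^1(U,F)\to\Ext^2(U,U)$ gives $\Ext^1(U,F)=0$. So deformations of $U$ inside $M$ are unobstructed, and $\Gr_{\mathbf u}(M)$ is smooth with tangent space $\Hom(U,F)$.

Consider the open set where, for each $i$, the subspace
\[
U(P_i)\subset M(P_i)=W_i\oplus\bigoplus_{a:i\to j}W_j
\]
projects isomorphically onto $W_i$. There the $U(P_i)$ are the graphs of the components of a unique $h\in R(W)$. Their images under all morphisms $P_i\to L$ span $U_h(L)$. Hence $U_h\subset U$, with equality by dimension. The map $U\mapsto h$ is therefore inverse to $h\mapsto U_h$.
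\end{proof}

We define $X$ to be the connected component of $\Gr_{\mathbf u}(M)$ containing $R(W)$. It is a smooth equivariant compactification of $R_\bd(Q)$. Let $\ell_L\in\operatorname{Pic}X$ be the class of $\det F(L)\simeq\det U(L)^*$.

\begin{prop}\label{prop:canonical}
One has $-K_X=\sum_id_i\,\ell_{P_i}+\sum_jd_j\,\ell_{I_j}$.
\end{prop}
\begin{proof}
The Auslander algebra is the path algebra of the Auslander--Reiten quiver modulo the mesh relations. The groups $\Ext^*(U,F)$ are computed by the complex
\begin{multline*}
\bigoplus_L\Hom(U(L),F(L))\to\bigoplus_{L\to L'}\Hom(U(L),F(L'))\\
\to\bigoplus_{L\text{ non-projective}}\Hom(U(\tau L),F(L)),
\end{multline*}
with sums over the vertices, arrows and meshes. By the previous proof this is a resolution of the tangent bundle of $X$. Taking determinants, we find that the coefficient of $\ell_L$ in $-K_X$ is
\[
\Bigl(\mathbf f(L)-\sum_{L\to L'}\mathbf f(L')+\mathbf f(\tau^{-1}L)\Bigr)+\Bigl(\mathbf u(L)-\sum_{L'\to L}\mathbf u(L')+\mathbf u(\tau L)\Bigr),
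\]
where undefined translates are read as zero. The first bracket vanishes by the almost split sequence unless $L=I_p$. In that case $\bigoplus L'=I_p/S_p$, and the bracket is $\mathbf f(S_p)$. Dually, the second bracket vanishes unless $L=P_p$, when it is $\mathbf u(S_p)$.
\end{proof}

\section{Construction of Calabi--Yau models}\label{sec:models}

\subsection{The model for zastava}
Apply the previous section with $W_i=V'_i$ for sources and $W_j=V_j$ for sinks. Let $Y=Y(V,V')$ be the total space of the vector bundle
\[
\mathcal E=\bigoplus_i\Hom(V_i,U(P_i))\oplus\bigoplus_j\Hom(F(I_j),V'_j)
\]
over $X$. The group $\GG$ acts on $Y$.

\begin{prop}\label{prop:Y}
The variety $Y$ is a Calabi--Yau model in case {\rm(Z)}.
\end{prop}
\begin{proof}
By Proposition \ref{prop:canonical}, $\det\mathcal E\simeq K_X$. Hence $K_Y$ is trivial.

A point of $Y$ consists of $U$, of maps $V_i\to M(P_i)$ with image in $U(P_i)$, and of maps $M(I_j)\to V'_j$ vanishing on $U(I_j)$. We write these maps as
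\begin{gather*}
(\phi_i,(f_a)_a):V_i\to V'_i\oplus\bigoplus_{a:i\to j}V_j,\\
(\phi_j,(-f'_a)_a):V_j\oplus\bigoplus_{a:i\to j}V'_i\to V'_j .
\end{gather*}
The triple $(f,f',\phi)$ is a point of $\bN$, and $Y$ is a subbundle of $X\times\bN$. So $Y\to\bN$ is projective. Over $U=U_h$ the conditions say that $\phi$ is arbitrary and
\begin{equation}\label{eq:chart}
f_a=h_a\phi_i,\qquad f'_a=\phi_jh_a .
\end{equation}
The part of this chart where $\phi$ is invertible is $Y^\circ$.
\end{proof}

We record three properties of $Y$. First, $\phi_jf_a=f'_a\phi_i$ holds everywhere, by density. Second, on the affine space with coordinates $(h,\phi)$ the form $\omega$ is a constant multiple of $d\phi\wedge dh$. Third, the action of $\eta\in R(W)$ on $M$ induces an automorphism of $Y$ which fixes $\phi$ and sends
\begin{equation}\label{eq:eta}
f_a\mapsto f_a+\eta_a\phi_i,\qquad\eta_a\in\Hom(V'_i,V_j).
\end{equation}

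\subsection{The model for slices}
Now assume (S), and let $K=(K_p)$ be a third copy of $V$. Let $\widetilde Y$ be the set of
\[
(y_1,y_2,\zeta,\zeta')\in Y(K,V)\times Y(K,V')\times\bigoplus_p\Hom(V_p\oplus V'_p,\C^{m_p})
\]
such that all the maps $(\phi_{1,p},\phi_{2,p}):K_p\to V_p\oplus V'_p$ are injective and
\begin{equation}\label{eq:glue}
f_1=f_2\ \text{ in }R(K),\qquad\zeta\phi_1=\zeta'\phi_2\ \text{ in }\bigoplus_p\Hom(K_p,\C^{m_p}).
\end{equation}
Here $(f_k,f'_k,\phi_k)=\pi(y_k)$. The group $GL(K)=\prod_pGL(K_p)$ acts freely on $\widetilde Y$.

\begin{prop}\label{prop:Ysharp}
One connected component $Y^\sharp$ of $\widetilde Y/GL(K)$ is a Calabi--Yau model in case {\rm(S)}.
\end{prop}
\begin{proof}
Put $x=(f'_1,\zeta)\in N$ and $x'=(f'_2,\zeta')\in N'$. Let $Y_0\subset\prod_p\Gr(d_p,V_p\oplus V'_p)\times N\times N'$ be the closed subscheme of triples $(K,x,x')$ such that $K$ is a subrepresentation of $(V,f'_1)\oplus(V',f'_2)$ killed by $(\zeta,-\zeta')$. Then $\widetilde Y$ is closed in the product of the frame bundle of $K$ over $Y_0$ with two copies of $X$. These copies have $GL(K)$-linearized ample line bundles. So the quotient exists and is projective over $Y_0$, hence over $N\oplus N'$.

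The equations \eqref{eq:glue} are transversal. Indeed, the automorphisms \eqref{eq:eta} change $f_{1,a}-f_{2,a}$ by $\eta_{1,a}\phi_{1,i}-\eta_{2,a}\phi_{2,i}$ and leave the second equation unchanged. By injectivity this is an arbitrary element of $\Hom(K_i,K_j)$. For the same reason, varying $(\zeta,\zeta')$ changes $\zeta\phi_1-\zeta'\phi_2$ arbitrarily. Thus $\widetilde Y$ is smooth, and adjunction gives a nowhere vanishing top form on it.

We compute the weight of this form under the scalars of $GL(K_p)$. Put $d_{\rm in}=\sum_{i\to p}d_i$ and $d_{\rm out}=\sum_{p\to j}d_j$. Each of the two forms $d\phi\wedge dh$ has weight $d_p(d_{\rm in}-d_p)$. The determinants of the targets of the two equations have weights $d_p(d_{\rm in}-d_{\rm out})$ and $-d_pm_p$. The total weight is
\[
2d_p(d_{\rm in}-d_p)-d_p(d_{\rm in}-d_{\rm out})+d_pm_p=d_p(m_p-2d_p+d_{\rm in}+d_{\rm out})=0 .
\]
So the form is $GL(K)$-invariant, and the quotient has trivial canonical bundle.

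Finally, consider the open set where $y_1$ and $y_2$ lie in the subsets $Y^\circ$ of their models. The map $(x,x',\phi_2\phi_1^{-1})$ identifies its quotient with the variety $Y^\circ$ of case (S). We let $Y^\sharp$ be the component containing it.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Small rank}
For $Q=A_1$, the model $Y$ is $\Hom(V,V')$ and $Z^d=\mathbb A^{2d}$. The model $Y^\sharp$ is the total space of $\Hom(\mathcal Q,\C^{2d})$, where $\mathcal Q$ is the quotient bundle on $\Gr(d,2d)$.

For $Q=A_2$ one gets Labelle's variety $X=\Gr(d_1,W_1\oplus W_2)$. If $\bd=(1,1)$, then $Y$ is the resolved conifold, and its equivariant quantum cohomology has five generators subject to one quadratic relation of rank four. This agrees with $Z^\bd=\{y_1y_2=(w_2-w_1)y_{12}\}$.

For the quiver $1\to2\leftarrow3$, the variety $X$ parametrizes subspaces
\[
U_1\subset W_1\oplus W_2,\quad U_3\subset W_2\oplus W_3,\quad U_1+U_3\subset U_2\subset W_1\oplus W_2\oplus W_3
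\]
with $\dim U_1=d_1$, $\dim U_3=d_3$ and $\dim U_2=d_1+d_3$. By Theorem \ref{thm:betti} and \cite[Example 1.2]{L25}, its Euler characteristic for $\bd=(k,k,k)$ is the $k$-th Ap\'ery number.

\subsection{Grassmannians of bimodules}
For an alternating quiver, the variety of \cite{FR25} is $\prod_{a:i\to j}\Gr(d_i,W_i\oplus W_j)$. Evaluating $U$ on the two-dimensional indecomposables gives a birational morphism from $X$ onto this product, which is the identity on $R_\bd(Q)$.

\subsection{Toric brick manifolds}
Let $Q$ be $1\to2\to\dots\to n$ and $\bd=(1,\dots,1)$. The brick manifold parametrizes lines $\mathfrak l_S\subset\C^S$, one for each interval $S\subset[1,n]$, compatible with the coordinate projections. It is a smooth toric variety. Its boundary divisors correspond to the proper intervals $S$: along the divisor of $S$, the coordinates in $S$ vanish to first order relative to the others \cite{E16,DSV19}.

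Let $Y$ be the total space of $\mathfrak l_{[1,n]}\oplus\bigoplus_{i<n}\mathfrak l_{[i,i+1]}$. Write its points as $\phi\in\mathfrak l_{[1,n]}$ and $(f_i,f'_i)\in\mathfrak l_{[i,i+1]}$. This defines a projective map $Y\to\bN$, and $Y^\circ$ is the locus where all $\phi_p\ne0$. The boundary divisors of $Y$ correspond to all intervals $S$, the full one giving $\{\phi=0\}$. Along the divisor of $S$, the form $d\phi$ vanishes to order $|S|-1$, and each of the $|S|-1$ arrows inside $S$ contributes a simple pole to $d\phi\wedge\prod_i(df_i/\phi_i)$. So this form has no zeros or poles, and $Y$ is a Calabi--Yau model in case (Z). The results of sections \ref{sec:betti}--\ref{sec:flag} apply to it.

\subsection{The nilpotent cone}
For type $A_{n-1}$ and $\bd=(n-1,\dots,2,1)$, the slice $\mathcal W^\bd$ is the nilpotent cone of $\mathfrak{sl}_n$. Theorem \ref{thmB} presents its coordinate ring as the quantum cohomology of $Y^\sharp$.

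\section{Betti numbers}\label{sec:betti}

From now on $Y$ is an arbitrary Calabi--Yau model, in either case, and $Q$ has any orientation.

\begin{thm}\label{thm:betti}
One has $\Delta(\la)>0$ for all non-zero admissible $\la$. The variety $Y$ has no odd cohomology, $H^2(Y)$ is spanned by classes of line bundles, and
\begin{equation}\label{eq:betti}
\sum_k\dim H^{2k}(Y)\,t^k=(t)_\bd^2\sum_{\la\text{ admissible dominant}}t^{\Delta(\la)}\Pi_\la(t).
\end{equation}
\end{thm}
\begin{proof}
Spread out $Y$, $\pi$, $\omega$ and the dense open embedding of $Y^\circ$ over a finitely generated subring of $\C$. Specialize to a finite field $\mathbb F$. Put $t=|\mathbb F|^{-1}$, $O=\mathbb F[[\varpi]]$ and $\mathbb K=\mathbb F((\varpi))$. Since $\omega$ vanishes nowhere, Weil's formula (see \cite{Ba99}) gives
\[
t^{\dim Y}|Y(\mathbb F)|=\int_{Y(O)}|\omega| .
\]
The complement of $Y^\circ(\mathbb K)$ has measure zero. As $\pi$ is proper, a point of $Y^\circ(\mathbb K)$ lies in $Y(O)$ exactly when its image in $\bN$ is integral. This means that $\phi\in G(O)\varpi^\la G(O)$ for an admissible dominant $\la$, and that both $x$ and $\phi\cdot x$ are integral.

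The double coset has volume $(t)_\bd^2\,t^{-\sum_\gamma\gamma(\la)_+}\Pi_\la(t)$ with respect to $|\omega_G|$. For $\phi$ in it, the allowed $x$ form a set of volume $t^{\sum_\xi(-\xi(\la))_+}$, and $|\det\phi_p|=t^{|\la|_p}$. By \eqref{eq:omega} and \eqref{eq:Delta}, the integral equals the right hand side of \eqref{eq:betti}.

The integral is finite, while $\Delta(k\la)=k\Delta(\la)$ and $\Pi_{k\la}=\Pi_\la$ for $k\ge1$. Hence $\Delta(\la)>0$ for $\la\ne0$. The series is a rational function of $t$, since $\Delta$ is linear and $\Pi_\la$ is constant on each open cone of a finite rational fan. So $|Y(\mathbb F)|$ is a rational function of $|\mathbb F|$. It takes integer values at infinitely many integers, and is therefore a polynomial.

By Katz's theorem \cite[Appendix]{HRV08}, this polynomial is the Hodge--Deligne polynomial of $Y$. The cohomology of a smooth semiprojective variety is pure \cite{HRV15}. Hence $H^*(Y)$ is even and of Hodge--Tate type, and Poincar\'e duality gives \eqref{eq:betti}. By purity, $H^2(Y)$ is spanned by restrictions of Hodge classes on a smooth compactification. These are algebraic by the Lefschetz $(1,1)$ theorem.
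\end{proof}

\begin{lem}\label{lem:grading}
The grading of $\cR$ defined by $Y$ is the loop rotation grading.
\end{lem}
\begin{proof}
In case (S) one computes
\[
\Delta(\veps_{p,r})+\Delta(-\veps_{p,r})=m_p+\sum_{j\sim p}d_j-2(d_p-1)=2 .
\]
Both terms are positive integers, so both are $1$. The linear function $\Delta(\la)-\Delta(-\la)$ thus vanishes on a basis.

In case (Z), fix $p$. Let $\Sigma\subset\bN$ be the locus where $\phi_jf_a=f'_a\phi_i$ for all $a$, and all $\phi_{p'}$ with $p'\ne p$ are invertible. It is smooth and irreducible. Coordinates on it are $\phi$, the $f'_a$ for arrows $a$ starting at $p$, and the $f_a$ for the other arrows. Over $\Sigma$ the map $\pi$ is proper and birational, hence an isomorphism outside codimension two. So $\omega$ has neither a zero nor a pole along $\det\phi_p=0$. Comparing with \eqref{eq:omega} gives $c_p=d_p-\sum_{p\to j}d_j$. Hence $\delta(\veps_{p,r})=d_p-\sum_{i\to p}d_i$.
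\end{proof}

In particular, $X$ has Poincar\'e polynomial $(t)_\bd^2J_\bd(t)$. For any model, $H^*_\GG(Y)$ is free over $\C[w,w']^{\fS\times\fS}$. By Theorems \ref{thm:BFN}(2) and \ref{thm:betti}, it has the same Hilbert series as $\cR$.

\section{Shift operators}\label{sec:shift}

Choose $\GG$-linearized ample line bundles $\cL_1,\dots,\cL_\rho$ whose classes form a basis of $H^2(Y)$. For a curve class $\beta$ put $q^\beta=\prod_\nu q_\nu^{\cL_\nu\cdot\beta}$. Let $\Lambda$ be the fraction field of $\C[[q_1,\dots,q_\rho]]$, placed in degree zero. Since $c_1(Y)=0$, the small quantum product $\star$ makes $H^*_\GG(Y)\otimes\C[[q]]$ a graded algebra. Extending scalars to $\Lambda$ gives $QH^*_\GG(Y)$. The quantum $D$-module is
\[
\cH=H^*_\GG(Y)[z]\otimes\Lambda,\qquad\nabla_\nu=z\,q_\nu\partial_{q_\nu}+c_1^\GG(\cL_\nu)\star .
\]
In this section we make $\cA$ act on $\cH$. Up to the restriction to admissible coweights, this action is a special case of \cite{CCL25}. We give the short direct argument, because we also need a statement about supports.

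\subsection{Recollections}
We follow \cite[\S\S2--3]{I17a}. A cocharacter $k$ of $\TT$ defines a bundle $Y_k\to\PP^1$ with fiber $Y$. The same construction turns a character $\chi$ into a line bundle of degree $-\chi(k)$ on $\PP^1$. It also extends the $\cL_\nu$ to $Y_k$, so $q^\beta$ makes sense for section classes $\beta$. Let $\overline{\mathcal M}_\beta$ be the space of genus zero stable maps to $Y_k$ of class $\beta$ with two marked points, lying over $0$ and $\infty$. The shift operator is
\[
\bS_k(\alpha)=\operatorname{tw}_k\sum_\beta q^\beta\,\ev_{\infty*}\bigl(\ev_0^*\alpha\cap[\overline{\mathcal M}_\beta]^{\rm vir}\bigr).
\]
The push-forward is defined by $\TT\times\C^*$-localization, and $z$ is the parameter of the rotation of $\PP^1$. The map $\operatorname{tw}_k$ identifies the cohomology of the fiber over $\infty$ with that of $Y$, substituting $(w,w')-kz$ for $(w,w')$.

Let $\bM=1+O(q)$ be the fundamental solution \cite[Proposition 2.2]{I17a}. Its coefficients are $\C(w,w',z)$-linear operators on localized cohomology. It has degree zero and commutes with $\fS\times\fS$, and
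\[
\bM\circ\nabla_\nu=\bigl(zq_\nu\partial_{q_\nu}+c_1^\GG(\cL_\nu)\cup\bigr)\circ\bM .
\]
Define an operator $\mathcal S_k$ on localized cohomology by its restrictions to the components $C$ of $Y^\TT$:
\begin{equation}\label{eq:S}
(\mathcal S_k\alpha)|_C=\prod_\nu q_\nu^{-\langle\cL_\nu|_C,k\rangle}\prod_\chi\frac{\prod_{c\le0}(\chi+cz)}{\prod_{c\le-\chi(k)}(\chi+cz)}\cdot e^{-z\partial_k}(\alpha|_C).
\end{equation}
Here $\chi$ runs over the equivariant Chern roots of the normal bundle of $C$, and $\chi(k)$ is the pairing of the corresponding weight with $k$.

We use two facts \cite[Theorem 3.14, Corollary 3.15]{I17a}. The first is
\begin{equation}\label{eq:intertwine}
\bM\circ\bS_k=\mathcal S_k\circ\bM .
\end{equation}
The second is that $\bS_k$ commutes with the big quantum connection, so that $\bS_k|_{z=0}$ commutes with quantum multiplication. These facts are stated in \cite{I17a} for semi-negative $k$. Their proof is a localization computation which is valid for all $k$ with localized coefficients; see \cite[Remark 3.10]{I17a}, \cite[\S8]{MO19} and \cite{CCL25}.

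Formulas \eqref{eq:S} and \eqref{eq:intertwine} have the following immediate consequences.
\begin{itemize}
\item The powers of $q$ in $\bS_k$ are bounded below, and $\bS_k\bS_l=\bS_{k+l}$.
\item One has $\tau\bS_k\tau^{-1}=\bS_{\tau k}$ for $\tau\in\fS\times\fS$.
\item The operators $\bS_k$ commute with the $\nabla_\nu$.
\item The degree of $\bS_k$ is the value on $k$ of the sum of the tangent weights at a fixed point. By \eqref{eq:omega}, this sum is $\sum_{p,r}c_p(w'_{p,r}-w_{p,r})+\sum_\xi\xi$.
\end{itemize}
Hence $D_\la\mapsto\bS_{(-\la,0)}$ defines an action of $\cD$ on localized cohomology in which $D_\la$ has degree $\delta(\la)$. It commutes with the $\nabla_\nu$ and with multiplication by the $w'_{p,r}$.

\subsection{Regularity}
\begin{lem}\label{lem:regular}
Let $\la$ be admissible and $\alpha\in H^*_\TT(Y)[z]$. Then the coefficients of $e_\la D_\la\alpha$ lie in $H^*_\TT(Y)[z]$. In case {\rm(Z)} with $\la\ne0$, they restrict to zero on $Y^\circ$.
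\end{lem}
\begin{proof}
Put $k=(-\la,0)$. The map $\pi$ induces a projective map from $Y_k$ to the vector bundle $\bN_k$ on $\PP^1$ associated with $\bN$. It contracts the vertical components of stable maps. So we get a proper map $\overline{\mathcal M}_\beta\to H^0(\PP^1,\bN_k)$.

Let $\Gamma$ be the subspace of sections vanishing at $\infty$, and choose an equivariant projection onto it. A section is determined by this projection and its value at $\infty$. Therefore the map $\overline{\mathcal M}_\beta\to Y\times\Gamma$ given by $\ev_\infty$ and the projection is proper. The push-forward along this map needs no localization. The further push-forward to $Y$ divides by the Euler class of $\Gamma$.

A weight $\xi$ of $N$ gives a summand of $\bN_k$ of degree $\xi(\la)$. After applying $\operatorname{tw}_k$, its sections vanishing at $\infty$ have weights $\xi+cz$ with $1\le c\le\xi(\la)$. The summands coming from $N'$ have degree zero. In case (Z), those coming from $\Hom(V_p,V'_p)$ have degrees $-\la_{p,r}\le0$. So the Euler class of $\Gamma$ is $e_\la$, which proves the first claim.

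For the second claim, choose $p$ with $|\la|_p>0$. On any stable map, $\det\phi_p$ is a section of a line bundle of degree $-|\la|_p$ on $\PP^1$, so it vanishes. Hence the image of $\ev_\infty$ misses $Y^\circ$.
\end{proof}

\begin{prop}\label{prop:action}
The algebra $\cA\otimes\Lambda$ acts on $\cH$ compatibly with the gradings. On $\cH/z\cH=QH^*_\GG(Y)$, an element $a$ acts as quantum multiplication by $a\cdot1$.
\end{prop}
\begin{proof}
We have $H^*_\TT(Y)=H^*_\GG(Y)\otimes_{\C[w,w']^{\fS\times\fS}}\C[w,w']$, with $\fS\times\fS$ acting on the second factor. Let $\alpha\in H^*_\GG(Y)[z]$, and let $\la$ be minuscule and admissible. By Lemma \ref{lem:regular}, the class $\psi e_\la D_\la\alpha$ is non-localized. It is invariant under $\fS_\la\times\fS$. Moreover
\[
\Theta_{\la,\psi}\,\alpha=\sum_{\tau\in\fS/\fS_\la}\tau\left(\frac{\psi e_\la D_\la\alpha}{\prod_{\gamma(\la)=1}\gamma}\right).
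\]
This symmetrization is the Gysin map of a product of Grassmannians, so it takes $\fS_\la$-invariant polynomials to $\fS$-invariant polynomials. Applying this to the coefficients in a basis of $H^*_\GG(Y)$, we see that $\Theta_{\la,\psi}\alpha\in\cH$. No completion is needed, since the operators are homogeneous and the graded pieces are finite-dimensional.

Modulo $z$, the operators $D_\la$, and hence all elements of $\cA$, commute with quantum multiplication. Thus $a\cdot\alpha=a\cdot(\alpha\star1)=\alpha\star(a\cdot1)$.
\end{proof}

\section{The isomorphism}\label{sec:iso}

We show that the module $\cH$ is freely generated by $1$. Since the Hilbert series are known to agree, it is enough to prove injectivity. This can be checked at one well-chosen fixed point. In this section a single index $r$ stands for a pair $(p,r)$.

\begin{lem}\label{lem:point}
There is an isolated $\TT$-fixed point $y\in Y$ such that the rational functions
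\[
g_r=\prod_\chi\chi^{-\chi(\veps_r,0)}\in\C(w,w'),
\]
where $\chi$ runs over the weights of $T_yY$, are algebraically independent over $\C(w)$.
\end{lem}
\begin{proof}
Let $T_\Delta\subset\TT$ be the diagonal torus. As $N$ has no zero weight, the $T_\Delta$-fixed points of $Y^\circ$ are the triples $(0,0,\phi)$ with $\phi$ diagonal. They form one free orbit of $\TT/T_\Delta$. The closure $\overline T$ of this orbit is a connected component of the smooth variety $Y^{T_\Delta}$, so it is a smooth toric variety. Its image in $\bN$ is closed and $\TT$-stable, hence contains $0$. By Borel's theorem, the fiber of $\overline T$ over $0$ contains a $\TT$-fixed point $y$.

The weights of $T_y\overline T$ have the form $\chi_l=\sum_ra_{lr}(w'_r-w_r)$ with an invertible matrix $(a_{lr})$. All other weights of $T_yY$ are non-trivial on $T_\Delta$. In particular $y$ is isolated. We have
\[
\frac{\partial\log g_r}{\partial w'_s}=-\sum_\chi\frac{\chi(\veps_r,0)\,\chi(0,\veps_s)}{\chi}.
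\]
Substitute $w'=w+\epsilon v$ with general $w$ and $v$, and let $\epsilon\to0$. Only the $\chi_l$ give poles, and the expression becomes
\[
\epsilon^{-1}\sum_l\frac{a_{lr}a_{ls}}{\sum_{r'}a_{lr'}v_{r'}}+O(1).
\]
The leading matrix is invertible. So the Jacobian of the $g_r$ with respect to $w'$ is non-zero.
\end{proof}

\begin{thm}\label{thm:main}
For every Calabi--Yau model $Y$, the map
\[
\cA\otimes\Lambda\to\cH,\qquad a\mapsto a\cdot1,
\]
is an isomorphism of graded $\cA\otimes\Lambda$-modules. Modulo $z$ it gives an isomorphism of graded algebras
\[
\Phi:\cR\otimes\Lambda\xrightarrow{\ \sim\ }QH^*_\GG(Y),
\]
which is linear over $\C[w]^\fS$.
\end{thm}
\begin{proof}
Suppose that $a\ne0$ and $a\cdot1=0$. After clearing denominators, we write $a$ as a finite sum $\sum_\la a_\la D_\la$ with $a_\la\in\C(w,z)[[q]]$, not all zero. Apply $\bM$ to $a\cdot1$ and restrict to the point $y$ of Lemma \ref{lem:point}. Put $\mathcal J=(\bM1)|_y=1+O(q)$. By \eqref{eq:intertwine} we get
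\[
\sum_\la a_\la\,q^{\kappa(\la)}\,g_\la\,\mathcal J(w+\la z,w',z,q)=0 .
\]
Here $q^{\kappa(\la)}$ is a Laurent monomial and $g_\la\in\C(w,w',z)$ is the product over $\chi$ in \eqref{eq:S} for $k=(-\la,0)$. The function $g_\la$ is regular at $z=0$, with value $\prod_rg_r^{\la_r}$.

Take the coefficient of the lowest monomial in $q$, in the graded lexicographic order, that occurs in some $a_\la q^{\kappa(\la)}$. This gives a non-trivial relation $\sum_\la a^0_\la g_\la=0$ with $a^0_\la\in\C(w,z)$. We may assume that the $a^0_\la$ are polynomials, not all divisible by $z$. Setting $z=0$, we obtain a non-trivial relation over $\C(w)$ between distinct Laurent monomials in the $g_r$. This contradicts Lemma \ref{lem:point}, so the map is injective.

Both sides are free graded $\Lambda[z]$-modules. By section \ref{sec:betti}, their reductions modulo $z$ have finite-dimensional graded pieces and equal Hilbert series. Hence the map is bijective. Its reduction $\Phi$ is then bijective too, and it is multiplicative by Proposition \ref{prop:action}.
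\end{proof}

This proves Theorem \ref{thmC}. Combined with Theorem \ref{thm:BFN}, Lemma \ref{lem:grading} and Propositions \ref{prop:Y} and \ref{prop:Ysharp}, it also proves Theorem \ref{thmB} and the part of Theorem \ref{thmA} that does not involve $n$.

\section{The second flag}\label{sec:flag}

We now work in case (Z), so that $\cR=\C[Z^\bd]$. Our aim is to find the preimages under $\Phi$ of the Chern classes of the $V'_p$. The tool is the Poisson bracket $\{a,b\}=z^{-1}[a,b]\bmod z$ on $\cR$, which has degree $-1$ and respects weights.

\subsection{The degree one part}
All weights of $\cR$ are non-negative, and the weight zero part is $\C[w]^\fS$. Put $h_p=\sum_rw_{p,r}$ and $h=\sum_ph_p$. For $F$ of weight $\be=(e_p)$ one has $\{F,h_p\}=e_pF$. In particular, the Poisson centralizer of $h$ is $\C[w]^\fS$.

By Theorem \ref{thm:BFN}(2) and \eqref{eq:DeltaZ}, the Lie algebra $\cR_1$ of elements of degree one is
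\[
\cR_1=\bigoplus_p\C h_p\oplus\fn ,
\]
where $\fn$ has one basis vector of weight $\be$ for each positive root $\be\le\bd$.

The next lemma says that the action of $\sU$ is Hamiltonian. This is close to computations in \cite{BDF16}; we verify the form we need.

\begin{lem}\label{lem:ham}
The vector fields on $Z^\bd$ induced by $\operatorname{Lie}\sU$ are exactly the derivations $\{F,\cdot\}$ with $F\in\fn$.
\end{lem}
\begin{proof}
Let $\partial_p$ be the derivation induced by $\mathsf e_p$, and let a dot denote $d/du$. The coefficient of $u^{d_p-1}$ in $B_p$ is
\[
b_p=\sum_r\frac{y_{p,r}}{\dot A_p(w_{p,r})}\in\fn .
\]
We first check that $\partial_p=-\{b_p,\cdot\}$. It suffices to do this on the $A_j$ and $B_j$.

From the definitions, $\partial_pA_p=B_p$ and $\partial_pA_j=0$ for $j\ne p$. Also $\partial_pB_j=0$ unless $j\sim p$. For $j\sim p$ we have the three-term Pl\"ucker relation
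\[
A_p\,\partial_pB_j+A_j\,\partial_jB_p=B_pB_j .
\]
Indeed, on the point $(gv_{p'})_{p'}$ with $g=\exp(x_p\mathsf f_p+x_j\mathsf f_j+x[\mathsf f_p,\mathsf f_j]+\cdots)$ it reads $(\frac12x_px_j+x)+(\frac12x_px_j-x)=x_px_j$, and it is homogeneous in each $\sigma_{p'}$. Putting $u=w_{j,s}$ gives
\[
\partial_py_{j,s}=y_{j,s}\,B_p(w_{j,s})/A_p(w_{j,s}).
\]

On the other side, the only non-zero brackets between the coordinates are
\[
\{y_{p,r},w_{p,r}\}=y_{p,r},\qquad\{y_{p,r},y_{j,s}\}=\frac{y_{p,r}\,y_{j,s}}{w_{p,r}-w_{j,s}}\quad(j\sim p).
\]
Lagrange interpolation now gives $\{b_p,A_p\}=-B_p$ and $\{b_p,y_{j,s}\}=-\partial_py_{j,s}$ for all $j\ne p$. It also gives $\partial b_p/\partial w_{p,s}=-\dot B_p(w_{p,s})/\dot A_p(w_{p,s})$. Hence $\{b_p,y_{p,s}\}=\dot B_p(w_{p,s})\{b_p,w_{p,s}\}$, which means that $\{b_p,B_p\}=0$. This proves $\partial_p=-\{b_p,\cdot\}$.

Taking iterated brackets, we see that the root vector $\mathsf e_\be$ of any positive root $\be$ acts as $\{F_\be,\cdot\}$ for some $F_\be\in\fn$ of weight $\be$. It remains to show that $F_\be\ne0$ when $\be\le\bd$. In that case
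\[
\sigma_p(u)=u^{d_p}\exp(u^{-1}\mathsf f_\be)v_p
\]
is a point of $Z^\bd$. At this point the derivative of $A_p$ along $\mathsf e_\be$ is $e_pu^{d_p-1}$, which is non-zero for some $p$.
\end{proof}

Thus $\sU_\bd$ is the group of the automorphisms $\exp\{F,\cdot\}$ with $F\in\fn$. These are graded Poisson automorphisms, and they do not change the weight zero component of a function. Since $\{F,h\}=(\sum_pe_p)F$ for $F$ of weight $\be$, induction on the height shows that
\begin{equation}\label{eq:orbit}
\sU_\bd\to\fn,\qquad n\mapsto h^n-h,
\end{equation}
is an isomorphism of varieties. It is $\sT$-equivariant.

\subsection{Identification of the flag}
\begin{thm}\label{thm:flag}
For every Calabi--Yau model in case {\rm(Z)}, there is a unique $n\in\sU_\bd(\Lambda)$ such that
\[
\Phi\bigl(A^n_p(u)\bigr)=\prod_r(u-w'_{p,r})\qquad\text{for all }p .
\]
It lies in no proper closed subset of $\sU_\bd$ which is defined over $\C$ and stable under conjugation by $\sT$.
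\end{thm}
\begin{proof}
For $\psi\in\C[w']^\fS$, define $\hat\theta(\psi)\in\cA\otimes\Lambda$ by $\hat\theta(\psi)\cdot1=\psi$. Its reduction modulo $z$ is $\theta(\psi)=\Phi^{-1}(\psi)$. Multiplication by $\psi$ commutes with $\cA$, so $\hat\theta(\psi_1)\hat\theta(\psi_2)\cdot1=\psi_1\psi_2$. By Theorem \ref{thm:main}, the $\hat\theta(\psi)$ commute with each other. Hence the $\theta(\psi)$ Poisson commute.

Next we find the weight zero component of $\theta(\psi)$. Restrict classes to $Y^\circ$. We have $H^*_\GG(Y^\circ)=\C[w]^\fS$, and $\psi(w')$ restricts to $\psi(w)$. The module $H^*_\TT(Y^\circ)$ is free over $\C[w]$. So by Lemma \ref{lem:regular}, the image of $\Theta_{\la,\psi'}$ restricts to zero for any $\la\ne0$ and any $\psi'$. It follows that $a\cdot1$ restricts to the weight zero component of $a$, for every $a\in\cA\otimes\Lambda$. Thus the weight zero component of $\theta(\psi)$ is $\psi(w)$.

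Put $\psi_0=\sum_{p,r}w'_{p,r}$ and $h'=\theta(\psi_0)$. Then $h'\in h+\fn\otimes\Lambda$, so by \eqref{eq:orbit} there is a unique $n$ with $h'=h^n$. For any $\psi$, the element $\theta(\psi)^{n^{-1}}$ Poisson commutes with $h$. It therefore equals its weight zero component, which is $\psi(w)$. So $\theta(\psi)=\psi(w)^n$, and the first claim follows.

For the second claim, define $\hat l_\nu\in\cA\otimes\Lambda$ by $\hat l_\nu\cdot1=c_1^\GG(\cL_\nu)=\nabla_\nu1$, and let $l_\nu$ be its reduction modulo $z$. As $\nabla_\nu$ commutes with $\cA$, we have
\[
\nabla_\nu(a\cdot1)=(zq_\nu\partial_{q_\nu}a+a\hat l_\nu)\cdot1\qquad(a\in\cA\otimes\Lambda).
\]
Take $a=\hat\theta(\psi_0)$. The left hand side is then $\psi_0\,\hat l_\nu\cdot1=\hat l_\nu a\cdot1$. Hence $zq_\nu\partial_{q_\nu}a=[\hat l_\nu,a]$, and so
\begin{equation}\label{eq:mirror}
q_\nu\partial_{q_\nu}h'=\{l_\nu,h'\}.
\end{equation}

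The space $H^2_\GG(Y)$ is spanned by the first Chern classes of the $\cL_\nu$, $V_p$ and $V'_p$. So $\cR_1\otimes\Lambda$ is spanned by the $l_\nu$, the $h_p$ and the $h_p^n$. The bracket with $h'=h^n$ maps $\cR_1\otimes\Lambda$ onto $\fn\otimes\Lambda$ and kills the $h^n_p$. By \eqref{eq:mirror}, the vectors $q_\nu\partial_{q_\nu}h'$ and $\{h_p,h'\}$ span $\fn\otimes\Lambda$.

Suppose that a non-zero complex polynomial on $\fn$, homogeneous for the weight grading, vanishes at $h'-h$. Choose one of least degree. Its differential at $h'-h$ kills the vectors $q_\nu\partial_{q_\nu}h'$ by the chain rule, and the vectors $\{h_p,h'\}$ by Euler's identity. So all its partial derivatives vanish at $h'-h$. They are again homogeneous for the weight grading, which contradicts minimality. By \eqref{eq:orbit}, this proves the second claim.
\end{proof}

The proof of Theorem \ref{thmA} is now complete. Setting the equivariant parameters to zero gives a presentation of the ordinary quantum cohomology:
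\begin{equation}\label{eq:nonequiv}
QH^*(Y)\simeq\bigl(\C[Z^\bd]\otimes\Lambda\bigr)\big/\bigl(\text{coefficients of }A_p-u^{d_p},\ A^n_p-u^{d_p}\bigr).
\end{equation}

We end with the consequences for $Z^\bd$ over $\C$. Let $X$ be the variety of section \ref{sec:grass}, let $D=\sum_{a:i\to j}d_id_j$ be its dimension, and let $\mathbb A^\bd$ be the space of tuples of monic polynomials of degrees $d_p$.

\begin{cor}\label{cor:general}
There is a flat family of graded algebras over $\C[[q]]$ with generic fiber $\C[Z^\bd]\otimes\Lambda$ and special fiber $H^*_{G_\bd}(X)\otimes\C[\mathbb A^\bd]$. Moreover, the following hold for general $n\in\sU$.
\begin{enumerate}
\item The map $(A,A^n):Z^\bd\to\mathbb A^\bd\times\mathbb A^\bd$ is finite and flat of degree $\chi_{\rm top}(X)$.
\item The coordinate ring of its fiber over the origin has Hilbert series $(t)_\bd^2J_\bd(t)$. It contains an element of degree one whose $(D-2k)$-th power maps degree $k$ isomorphically onto degree $D-k$, for all $k\le D/2$.
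\item There are exactly $\chi_{\rm top}(X)$ based maps $\PP^1\to\sG/\sB$ of degree $\bd$ which meet the Schubert divisors of the two flags in prescribed general divisors on $\mathbb A^1$.
\end{enumerate}
\end{cor}
\begin{proof}
The family is $(H^*_\GG(Y)\otimes\C[[q]],\star)$ for the vector bundle $Y$ of Proposition \ref{prop:Y}. By Theorems \ref{thm:main} and \ref{thm:flag}, the ring $\C[Z^\bd]\otimes\Lambda$ is free of rank $\chi_{\rm top}(X)$ over the polynomial ring generated by the coefficients of the $A_p$ and $A_p^n$, for a $\Lambda$-point $n$. In particular, we recover the fact that $Z^\bd$ is Cohen--Macaulay \cite{BF14}.

The set of $n\in\sU_\bd$ for which these coefficients form a system of parameters is open. It has a $\Lambda$-point, so it is non-empty. On it the coefficients form a regular sequence. This gives (1) and the Hilbert series in (2).

The Lefschetz property is an open condition on this set. It holds for the ring \eqref{eq:nonequiv}, because that ring is a graded deformation of $H^*(X)$ and $X$ is smooth and projective. So it holds for general $n$.

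Finally, a general fiber of the finite map in (1) is reduced and lies in the dense open subset of $Z^\bd$ formed by honest maps. This gives (3).
\end{proof}

\end{document}
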